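# The analyticity threshold for the inhomogeneous Landau equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Gevrey regularity of solutions of the inhomogeneous Landau equation with Gaussian tails, for all potentials $-3\le\gamma\le1$ and with no smallness assumption. For $\gamma\ge0$, solutions are real analytic in $(t,x,v)$. For $\gamma<0$, they are Gevrey of order $1-\gamma/4$ in $t$ and $\max\{1,(2-\gamma)/4\}$ in $(x,v)$. These exponents are optimal for the nonlinear equation whenever they exceed $1$. In particular, analytic smoothing is false for the Coulomb potential: generically the mass density is of class $G^{5/4}$ and nowhere better, even on the torus and arbitrarily close to equilibrium.

## 1. Introduction

For $x,v\in\mathbb R^3$ and $-3\le\gamma\le1$, consider
$$Yf=Q(f,f),\qquad Y=\partial_t+v\cdot\nabla_x,$$
$$Q(g,h)=\nabla_v\cdot(a_g\nabla_vh-b_gh)=a_g:D_v^2h+c_gh .$$
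Here $a_g,b_g,c_g$ are the convolutions in $v$ of $g$ with
$$a(z)=|z|^\gamma(|z|^2I-z\otimes z),\qquad b(z)=-2|z|^\gamma z,\qquad c=-\nabla\cdot b .$$
Thus $c=2(\gamma+3)|z|^\gamma$ if $\gamma>-3$, and $c=8\pi\delta_0$ in the Coulomb case $\gamma=-3$. No decay in $x$ is assumed, so solutions on $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ are included. We write $\rho=\int f\,dv$ and $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.

A function is $G^\sigma$ in a variable on a set if its $N$-th derivatives in that variable are bounded there by $C^{N+1}N!^\sigma$. The case $\sigma=1$ is analyticity. The question is whether the Landau equation, like the heat equation, makes its solutions analytic.

### Previous results

*Close to $\mu$.* Analyticity in $(x,v)$ was proved by Morimoto–Xu [1] for $\gamma=0$ and by Cao–Li–Xu [2] for hard potentials. Xu–Xu [3] added Gelfand–Shilov estimates. Cao–Xu–Xu [4] treated $-3<\gamma<0$, obtaining the index $\max\{1,(2-\gamma)/4\}$ for Gaussian weights, after work of He–Ji–Li [5] on the Boltzmann equation. Li–Liu–Wang [6] obtained the natural short-time radii for the Boltzmann equation with hard potentials and noted the Landau analogue. All these results require small data.

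*Large data.* Under bounds on the macroscopic densities, solutions are Hölder continuous (Golse–Imbert–Mouhot–Vasseur [7]) and $C^\infty$ (Henderson–Snelson [8], Snelson [9]). To my knowledge, large-data analyticity was known only in the spatially homogeneous case [10].

*Lower bounds.* He–Ji [11] showed that polynomial tails limit Sobolev smoothing for the soft-potential Boltzmann equation. I know of no earlier proof that the Gevrey index above is attained by the nonlinear Landau equation.

### New results

Set
$$s_t=\max\{1,\,1-\gamma/4\},\qquad s=\max\{1,\,(2-\gamma)/4\}.$$
For a Hilbert space $Z$ of functions of $v$, write $H^2Z=H^2(\mathbb R^3_x;Z)$ and
$$\|u\|_{H^2_{ul}Z}=\sup_y\|\psi_yu\|_{H^2Z},\qquad \psi_y(x)=e^{-\langle x-y\rangle}.$$
A *regular solution* on $(0,T]$ is a smooth solution $f\ge0$ such that $f$ and each of its derivatives is bounded on $[t_0,T]\times\mathbb R^6$ for every $t_0>0$. These bounds do not enter our constants.

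**Theorem 1.** Let $-3\le\gamma\le1$. Let $f$ be a regular solution such that, for some $m_0,\kappa_0,M>0$,
$$\rho\ge m_0,\qquad \sup_t\|e^{\kappa_0\langle v\rangle^2}f\|^2_{H^2_{ul}L^2}+\int_0^T\|e^{\kappa_0\langle v\rangle^2}\nabla_vf\|^2_{H^2_{ul}L^2}\,dt\le M^2. \tag{H}$$
There are $\kappa,C>0$, depending only on $\gamma,m_0,\kappa_0,M$, such that for all $j,\alpha,\beta$ and $t\in(0,T]$,
$$\|e^{\kappa\langle v\rangle^2}\partial_t^j\partial_x^\alpha\partial_v^\beta f(t)\|_{H^2_{ul}L^2}\le \frac{C^{1+j+|\alpha|+|\beta|}\;j!^{s_t}\,(\alpha!\,\beta!)^{s}}{\min(t,1)^{(3j+3|\alpha|+|\beta|)/2}} .$$

The constant $M$ is arbitrary. The radii $t^{3/2}$ in $x$ and $t^{1/2}$ in $v$ are those of the Kolmogorov equation.

**Corollary 2.** Let $f$ be a bounded weak solution in the sense of [8, 9]. Assume that its mass, energy and entropy densities are bounded above and that $\rho\ge m_0>0$.

1. If $0<\gamma\le1$ and $\int|v|^{2+\gamma}f\,dv$ is bounded, then $f$ is real analytic in $(t,x,v)$ for $t>0$.
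2. Let $\gamma<0$ and let $f(0)$ be bounded by a Gaussian in $v$. If $\gamma\le-2$, assume also that $\int|v|^pf\,dv$ is bounded for an integer $p>3|\gamma|/(5+\gamma)$. Then for $t>0$, $f$ is $G^{s_t}$ in $t$ and $G^s$ in $(x,v)$. In particular, it is analytic in $(x,v)$ if $\gamma\ge-2$.

*Proof.* Under these hypotheses, [9, Corollary 1.2] and the main theorem of [8] state that $f$ is smooth and that each derivative has a Gaussian bound on $[t_0,T]\times\mathbb R^6$. Apply Theorem 1 from time $t_0$. ∎

Theorem 1 also gives backward uniqueness and unique continuation for $\gamma\ge0$: two such solutions that agree at one time on an open subset of $\mathbb R^6$ agree on $(0,T]$. Indeed, they agree everywhere at that time, and the equation then determines all time derivatives.

For the converse, fix any $K>0$. Let $\mathcal B$ be the convex set of smooth real $g(x,v)$ with $\|g\|_\infty<1/2$ and $\|g\|_{C^8}<K$. Let $f^g$ be the solution with initial datum $(1+g)\mu$. For $\Omega=\mathbb R^3$ or $\mathbb T^3$, the set
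$$\mathcal X(\Omega)=\mathcal B\cap\mathcal S(\Omega\times\mathbb R^3)$$
is open in Schwartz space, hence a Baire space. *Generic* means belonging to a dense $G_\delta$ subset, and *nowhere* means on no nonempty open set.

**Theorem 3.** Let $-3\le\gamma<0$. There is $T>0$ such that every $f^g$, $g\in\mathcal B$, exists on $[0,T]$ and satisfies the hypotheses of Theorem 1. Moreover:

**(a)** For generic $g\in\mathcal X(\mathbb R^3)$ and all $\sigma<s_t$, $f^g$ is nowhere $G^\sigma$ in $t$. In particular, it is nowhere analytic in $(0,T)\times\mathbb R^6$.

**(b)** Let $\gamma<-2$. For generic $g\in\mathcal X(\mathbb R^3)$ and all $\sigma<s$, $f^g$ is nowhere $G^\sigma$ in $x$. For every rational $(t,x)\in(0,T)\times\mathbb R^3$, the function $f^g(t,x,\cdot)$ is not $G^\sigma$ uniformly on $\mathbb R^3$.

**(c)** Let $\gamma<-2$ and $\Omega=\mathbb R^3$ or $\mathbb T^3$. For generic $g\in\mathcal X(\Omega)$, all $\sigma<s$ and all rational $t\in(0,T)$, the density $\rho(t,\cdot)$ is nowhere $G^\sigma$.

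Together the theorems give the following picture.

| Potential | Regularity in $t$ | Regularity in $(x,v)$ |
|---|---|---|
| $0\le\gamma\le1$ | analytic | analytic |
| $-2\le\gamma<0$ | $G^{1-\gamma/4}$, sharp | analytic |
| $-3<\gamma<-2$ | $G^{1-\gamma/4}$, sharp | $G^{(2-\gamma)/4}$, sharp |
| Coulomb | $G^{7/4}$, sharp | $G^{5/4}$, sharp |

Sharpness in $t$ is proved only for $x\in\mathbb R^3$. Global existence for large data is not addressed.

### Method

We embed $f$ in a family of accelerated, time-reparametrized copies and estimate the Taylor coefficients in the parameter. This is a version of Angenent's parameter trick [12]. The accelerations are generated by vector fields of the type used in [2, 3]. We also use Guo's anisotropic norm [13] and time-decreasing Gaussian weights as in [14].

For Theorem 3 we add a faint beam of fast particles. For soft potentials, the front of the beam stays sharper than better Gevrey regularity would allow. The passage to the torus uses rotation invariance and the three-square theorem.

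## 2. A linear estimate

Define
$$|\xi|_v^2=\langle v\rangle^\gamma(|\xi|^2+|v\times\xi|^2),\qquad \|u\|_{\mathcal D}^2=\int\big(|\nabla u|_v^2+\langle v\rangle^{\gamma+2}u^2\big)dv,\qquad \|g\|_*=\|\langle v\rangle^7g\|_{L^2}.$$
Let $\mathcal D'$ be the dual of $\mathcal D$. For $0<\nu\le1$ put $Q_\nu(g,u)=e^{\nu\langle v\rangle^2}Q(g,e^{-\nu\langle v\rangle^2}u)$.

**Lemma 4.** We have
$$\|Q_\nu(g,u)\|_{\mathcal D'}\le C\|g\|_*\|u\|_{\mathcal D}. \tag{2.1}$$
Suppose $g\ge0$, $\int g\ge m_0$ and $\|g\|_*\le M_1$. There are $\nu_*\in(0,1]$ and $c,C>0$, depending only on $\gamma,m_0,M_1$, such that for $\nu\le\nu_*$,
$$(Q_\nu(g,u),u)\le-c\nu\|u\|_{\mathcal D}^2+C\|\langle v\rangle u\|_{L^2}^2. \tag{2.2}$$

*Proof. Upper bounds.* We have $a(v-w)\xi\cdot\xi=|v-w|^\gamma|(v-w)\times\xi|^2$. For $|v-w|\ge1$ this is at most $C\langle w\rangle^5|\xi|_v^2$. Since $a\in L^2(B_1)$, the region $|v-w|<1$ contributes at most $C\langle v\rangle^{-7}\|g\|_*|\xi|^2$ to the convolution. By Cauchy–Schwarz,
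$$|a_g\xi\cdot\xi'|\le C\|g\|_*|\xi|_v|\xi'|_v. \tag{2.3}$$

Split $b_g$ in the same way. The far part is at most $C\|g\|_*\langle v\rangle^{\gamma+1}$. Since $b\in L^{4/3}(B_1)$, the near part multiplied by $\langle v\rangle^7$ has $L^4$ norm at most $C\|g\|_*$. Applying the Gagliardo–Nirenberg inequality to $\|\langle v\rangle^{\gamma/2}u\|_{L^4}$ gives
$$\|\langle v\rangle^{-\gamma/2}b_gu\|_{L^2}\le C\|g\|_*\|\langle v\rangle^{1+\gamma/2}u\|_{L^2}^{1/4}\|u\|_{\mathcal D}^{3/4}. \tag{2.4}$$
Now (2.1) follows from $|v|_v\le\langle v\rangle^{1+\gamma/2}$ and
$$(Q_\nu(g,u),u')=-\int\big[a_g(\nabla u-2\nu vu)-b_gu\big]\cdot(\nabla u'+2\nu vu')\,dv .$$

*Ellipticity.* Choose $r=r(m_0,M_1)$ with $\int_{B_r}g\ge3m_0/4$, and let $|\xi|=1$. The part of $B_r$ within distance $r'$ of the line $v+\mathbb R\xi$ has volume at most $2\pi rr'^2$. For small $r'=r'(m_0,M_1)$ it therefore carries mass at most $m_0/4$. On the rest of $B_r$,
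$$|(v-w)\times\xi|\ge\max(r',|v\times\xi|-r),\qquad |v-w|\approx\langle v\rangle .$$
Hence $a_g\xi\cdot\xi\ge c|\xi|_v^2$.

*Proof of (2.2).* We have
$$(Q_\nu(g,u),u)=-\int a_g\nabla u\cdot\nabla u+\int(4\nu^2a_gv\cdot v+2\nu b_g\cdot v)u^2+\int u\,b_g\cdot\nabla u .$$
If $\gamma\le0$, then $\langle v\rangle^{1+\gamma/2}\le\langle v\rangle$. So (2.2) follows from ellipticity, (2.3), (2.4) and Young's inequality.

If $0<\gamma\le1$, the last integral equals $\frac12\int c_gu^2\le C\|\langle v\rangle u\|^2_{L^2}$. Also $b_g=-2(\int g)|v|^\gamma v+O(\langle v\rangle^\gamma)$, so
$$4\nu^2a_gv\cdot v+2\nu b_g\cdot v\le(C\nu^2-4m_0\nu)\langle v\rangle^{\gamma+2}+C\langle v\rangle^2 .$$
Taking $\nu_*$ small finishes the proof. ∎

Under (H), Sobolev embedding gives $\|f(t,x,\cdot)\|_*\le M_1$, with $M_1$ depending on $M,\kappa_0$. Fix $\kappa=\min(\nu_*/3,\kappa_0/6)$.

Let $I$ be an interval of length $\tau\le1$ with left endpoint $t_-$. A weight $W=e^{\nu(t)\langle v\rangle^2}$ is *admissible* if $\kappa\le\nu\le3\kappa$ and $\nu'=-\kappa/\tau$ on $I$. Set
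$$\|h\|_{W,y}=\sup_I\|\psi_yWh\|_{H^2L^2}+\|\psi_yWh\|_{L^2(I;H^2\mathcal D)},\qquad \|h\|_W=\sup_y\|h\|_{W,y}.$$

Multiplication by $e^{-\theta\langle v\rangle^2}$ is bounded on $\mathcal D$, uniformly for $0\le\theta\le1$. Hence $\|h\|_W\le C\|h\|_{W'}$ for admissible $W\le W'$.

The algebra property of $H^2$ on unit cubes shows that a bounded bilinear map $Z_1\times Z_2\to Z_3$ sends $H^2_{ul}Z_1\times H^2Z_2$ boundedly to $H^2Z_3$. The same holds with the roles of the two factors exchanged. Thus (2.1) gives
$$\|\psi_yWQ(h_1,h_2)\|_{L^2(I;H^2\mathcal D')}\le C\|h_1\|_W\|h_2\|_W. \tag{2.5}$$

**Proposition 5.** There are $\tau_0\in(0,1]$ and $C$, depending only on $\gamma,m_0,\kappa_0,M$, with the following property. Let $\tau\le\tau_0$, let $W$ be admissible, and let $f,\tilde f\ge0$ satisfy (H) on $I$. Suppose
$$Yh=Q(\tilde f,h)+Q(h,f)+S_1+S_2,$$
where $D^j_{x,v}h$ ($j\le4$) and $\partial_tD_x^jh$ ($j\le2$) are continuous and $O(e^{-4\kappa\langle v\rangle^2})$. Then for every $y$,
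$$\|h\|_{W,y}\le C\Big(\|\psi_yWh(t_-)\|_{H^2L^2}+\|\psi_yWS_1\|_{L^2(I;H^2\mathcal D')}+\tau^{1/2}\|\langle v\rangle^{-1}\psi_yWS_2\|_{L^2(I;H^2L^2)}\Big).$$

*Proof.* The function $U=\psi_yWh$ solves
$$YU+\tfrac\kappa\tau\langle v\rangle^2U=Q_\nu(\tilde f,U)+Q_\nu(\psi_yh,Wf)+(v\cdot\nabla_x\log\psi_y)U+\psi_yW(S_1+S_2).$$
Apply $\partial_x^\alpha$ with $|\alpha|\le2$, and pair with $\partial_x^\alpha U$. Use (2.2) for the leading term.

On each unit cube, $\|U\|_{L^\infty\mathcal D}+\|\nabla_xU\|_{L^4\mathcal D}\le\epsilon\|U\|_{H^2\mathcal D}+C_\epsilon\|U\|_{L^2\mathcal D}$. Combining this with (2.1) and summing over cubes gives
$$\|[\partial_x^\alpha,Q_\nu(\tilde f,\cdot)]U\|_{L^2\mathcal D'}\le\epsilon\|U\|_{H^2\mathcal D}+C_\epsilon\|U\|_{L^2\mathcal D}.$$
There is no commutator when $\alpha=0$. We therefore absorb the commutators by taking $\epsilon$ small and adding a large multiple of the $\alpha=0$ identity. This defines an energy $\mathcal E\approx\|U\|^2_{H^2L^2}$.

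Next,
$$\|Q_\nu(\psi_yh,Wf)\|_{H^2\mathcal D'}\le C\|U\|_{H^2L^2}\|Wf\|_{H^2_{ul}\mathcal D}.$$
The term containing $\nabla_x\log\psi_y$ contributes at most $C\|\langle v\rangle U\|^2_{H^2L^2}$. Young's inequality now gives
$$\begin{aligned}\mathcal E'+c\|U\|^2_{H^2\mathcal D}+\big(\tfrac\kappa\tau-C\big)\|\langle v\rangle U\|^2_{H^2L^2}\le{}& C\|Wf\|^2_{H^2_{ul}\mathcal D}\,\mathcal E+C\|\psi_yWS_1\|^2_{H^2\mathcal D'}\\&+C\tau\|\langle v\rangle^{-1}\psi_yWS_2\|^2_{H^2L^2}.\end{aligned}$$
Take $\tau_0\le\kappa/C$. By (H), $\int_I\|Wf\|^2_{H^2_{ul}\mathcal D}\,dt\le C$, so Gronwall's lemma concludes. ∎

## 3. Proof of Theorem 1

Interpolate on unit cubes between (H) and the bounds on high derivatives. This shows that, away from $t=0$, every derivative of $f$ is $O(e^{-\kappa'\langle v\rangle^2})$ for each $\kappa'<\kappa_0$, which justifies the calculations below.

Fix $t_1\in(0,T)$; the case $t_1=T$ follows by continuity. Put $\tau=\min(\tau_0,t_1/2)$ and $I=[t_1-\tau,t_1]$. Fix $N\ge1$ and $(p,q,r)$ in the unit ball of $\mathbb R\times\mathbb R^3\times\mathbb R^3$. All constants below are independent of these choices.

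**Step 1: a family of changes of frame.** Let $\zeta$ be smooth, equal to $0$ near $-1$ and to $1$ near $0$. With $\theta=(t-t_1)/\tau$, set
$$\phi(t)=\tau^{3/2}N^{1-s_t}p\,\zeta(\theta),\qquad X(t)=\tau^{3/2}N^{1-s}(q+\theta r)\zeta(\theta).$$
Then
$$|\phi'|+|X'|\le C,\qquad \tau^{1/2}|\phi''|\le CN^{1-s_t},\qquad \tau^{1/2}|X''|\le CN^{1-s}. \tag{3.1}$$
For small real $\epsilon$, let $\lambda=1+\epsilon\phi'$ and
$$F^\epsilon(t,x,v)=\lambda^{-2-\gamma}f\Big(t+\epsilon\phi,\;x+\epsilon X,\;\frac{v+\epsilon X'}{\lambda}\Big).$$
The operator $Q$ commutes with translations in $v$, and $Q(g(\cdot/\lambda),g(\cdot/\lambda))=\lambda^{3+\gamma}Q(g,g)(\cdot/\lambda)$. The chain rule therefore gives
$$YF^\epsilon=Q(F^\epsilon,F^\epsilon)+\epsilon X''\cdot\nabla_vF^\epsilon-\frac{\epsilon\phi''}{1+\epsilon\phi'}\big((v+\epsilon X')\cdot\nabla_v+2+\gamma\big)F^\epsilon .$$
The new terms contain no derivative in $t$ or $x$. Write them as $\sum_{k\ge1}\epsilon^kB_kF^\epsilon$. The operators $B_k$ do not depend on $x$, and (3.1) gives
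$$\tau^{1/2}\langle v\rangle^{-1}|B_kh|\le C^k\big(N^{1-s}\langle v\rangle^{-1}+N^{1-s_t}\big)(|\nabla_vh|+|h|). \tag{3.2}$$

Let $f_n=\frac1{n!}\partial_\epsilon^nF^\epsilon|_{\epsilon=0}$. Then $f_0=f$. For $n\ge1$, $f_n$ vanishes at $t_1-\tau$ and
$$Yf_n=Q(f,f_n)+Q(f_n,f)+\sum_{k=1}^{n-1}Q(f_k,f_{n-k})+\sum_{k=1}^nB_kf_{n-k}. \tag{3.3}$$

**Step 2: the weights.** For $0\le n\le N$, use the admissible weights
$$W_n=\exp\Big(\kappa\Big(2-\frac nN+\frac{t_1-t}\tau\Big)\langle v\rangle^2\Big),\qquad A_n=\|f_n\|_{W_n}.$$
For $k\ge1$ and real $m$,
$$\langle v\rangle^m\,W_n/W_{n-k}\le\langle v\rangle^me^{-\kappa\langle v\rangle^2/N}\le C_mN^{m_+/2}.$$
Our exponents satisfy $s-1=\frac12(-\frac\gamma2-1)_+$ and $s_t-1=\frac12(-\frac\gamma2)_+$. Taking $m=-\frac\gamma2-1$ and $m=-\frac\gamma2$, we deduce from (3.2) that
$$\tau^{1/2}\|\langle v\rangle^{-1}W_nB_kh\|_{L^2_v}\le C^k\big\|\langle v\rangle^{\gamma/2}W_{n-k}(|\nabla_vh|+|h|)\big\|_{L^2_v}\le C^{k+1}\|W_{n-k}h\|_{\mathcal D}.$$

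Apply Proposition 5 to (3.3), with the two sums as $S_1$ and $S_2$. By (2.5),
$$A_0\le C,\qquad A_n\le C\sum_{k=1}^{n-1}A_kA_{n-k}+\sum_{k=1}^nC^kA_{n-k}\quad(1\le n\le N).$$
By the analytic implicit function theorem, the equation
$$Z=CZ^2+\frac{Cz}{1-Cz}(C+Z)$$
has a holomorphic solution $Z(z)$ near $0$ with $Z(0)=0$. The Taylor coefficients of $C+Z$ satisfy the same recursion with equality. Hence $A_n\le C_1^{n+1}$, with $C_1$ independent of $N$.

**Step 3: conclusion.** At $t=t_1$ we have $\lambda=1$, so
$$f_N(t_1)=\frac1{N!}\Big(\tau^{3/2}N^{1-s_t}p\,\partial_t+\tau^{3/2}N^{1-s}q\cdot\nabla_x+\tau^{1/2}N^{1-s}r\cdot\nabla_v\Big)^Nf(t_1).$$
By polarization, the norm of a symmetric $N$-linear map is at most $N^N/N!$ times its norm on the diagonal. Thus, for $j+|\alpha|+|\beta|=N$,
$$\|e^{\kappa\langle v\rangle^2}\partial_t^j\partial_x^\alpha\partial_v^\beta f(t_1)\|_{H^2_{ul}L^2}\le C_1^{N+1}\tau^{-(3j+3|\alpha|+|\beta|)/2}N^{s_tj+s(|\alpha|+|\beta|)}.$$
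Applying $N^m\le e^Nm!$ to each of the seven indices proves the theorem. ∎

## 4. Dependence on the initial data

From now on $-3\le\gamma<0$.

We use the local existence theorem of Henderson–Snelson–Tarfulea [14, Theorem 1.1 and its proof in §3]. If $f_{\rm in}\ge0$ and $e^{\langle v\rangle^2/4}f_{\rm in}\in H^8_{ul}(\mathbb R^6)$, it gives a solution $f\ge0$ with $e^{\langle v\rangle^2/8}f\in C([0,T];H^8_{ul})$, unique in the class considered there. Both $T$ and the norm of the solution are controlled by the norm of the datum.

Consequently, uniformly for $g\in\mathcal B$,
$$|D^j_{x,v}f^g|\le Ce^{-|v|^2/8}\quad\text{on }[0,T]\times\mathbb R^6,\qquad j\le4. \tag{4.1}$$
In particular $|\partial_t\rho|\le C$, so $\rho\ge1/4$ after shrinking $T$. By [8], $f^g$ is a regular solution. Thus (H) and Theorem 1 hold uniformly on $\mathcal B$.

Shrink $T$ again so that $T\le\tau_0$, and fix an admissible $W$ on $I=[0,T]$. Applied to differences, Proposition 5 shows that $g\mapsto f^g$ is continuous from $\mathcal X(\Omega)$ to the norm $\|\cdot\|_W$. By Theorem 1 and interpolation, it is also continuous into $C^\infty_{\rm loc}((0,T)\times\mathbb R^6)$.

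**Lemma 6.** Let $g_0,g_1\in\mathcal B$ and $f_\theta=f^{(1-\theta)g_0+\theta g_1}$ for $\theta\in[0,1]$.

1. As $\theta\to0$, $(f_\theta-f_0)/\theta$ converges in $\|\cdot\|_W$, with error at most $C\theta$.
2. Let $\ell$ be linear with $|\ell(h)|\le\|h\|_W$. If $|\ell(f_\theta)|\le\epsilon$ on an interval of length $r>0$, then $|\ell(f_\theta)|\le C\epsilon^c$ on $[0,1]$.

The constants $C,c>0$ do not depend on $g_0,g_1,\ell,\epsilon$.

*Proof.* For distinct nodes, let $h=f[\theta_0,\dots,\theta_n]$ be the divided difference in $\theta$. The Leibniz rule for divided differences gives
$$Yh=Q(f_{\theta_0},h)+Q(h,f_{\theta_n})+\sum_{k=1}^{n-1}Q\big(f[\theta_0,\dots,\theta_k],f[\theta_k,\dots,\theta_n]\big).$$
The initial value is $(g_1-g_0)\mu$ if $n=1$, and $0$ if $n\ge2$. Let $A_n$ be the supremum of $\|h\|_W$ over all nodes. Proposition 5 and (2.5) give $A_1\le C$ and $A_n\le C\sum_{k=1}^{n-1}A_kA_{n-k}$ for $n\ge2$. Hence $A_n\le C_1^n$.

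The case $n=2$ proves (1). The bounds for all $n$ show that $\theta\mapsto\ell(f_\theta)$ is smooth, with $n$-th derivative at most $C_1^nn!$. It therefore extends to a uniformly bounded holomorphic function on a fixed neighborhood of $[0,1]$. The two-constants theorem gives (2). ∎

## 5. A fast beam keeps a sharp front

For a function of $v$, put
$$[h]=\int\langle v\rangle^{\gamma+2}|h|\,dv+\sup_v\langle v\rangle^{-3}|h| .$$
Splitting the convolutions at $|v-w|=1$ gives $|a_h|+|c_h|\le C\langle v\rangle^3[h]$. So for any two solutions $f,\tilde f$ from Section 4, (4.1) and (2.3) imply
$$|Q(h,f)|\le C_0e^{-|v|^2/10}[h],\qquad 0\le a_{\tilde f}\xi\cdot\xi\le C_0|\xi|_v^2,\qquad 0\le c_{\tilde f}\le C_0\langle v\rangle^\gamma. \tag{5.1}$$
Let $\mathcal P=Y-a_{\tilde f}:D_v^2$.

**Lemma 7.** Let $0\le w(v)\le C_0e^{-|v|^2/10}$. On $[0,T]\times\mathbb R^6$, let $u=O(\langle v\rangle^{-7})$ be $C^1$ in $(t,x)$ and $C^2$ in $v$, and let $B>0$ be smooth with $[B]<\infty$. Suppose that $|u|\le B$ at $t=0$ and that
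$$|\mathcal Pu|\le C_0|u|+w[u]+S,\qquad \mathcal PB\ge C_0B+w[B]+S.$$
Then $|u|\le B$.

*Proof.* Let $\Psi=(1+|x|^2+|v|^2)^{1/2}\langle v\rangle^{-7}$. Then $|\mathcal P\Psi|+w[\Psi]\le C\Psi$. For large $A$ and any $\epsilon>0$, the function $B_\epsilon=B+\epsilon e^{At}\Psi$ satisfies the inequality for $B$ strictly.

Since $u/\Psi\to0$ at infinity, a failure of $|u|<B_\epsilon$ produces a first contact point, where $B_\epsilon=\pm u$. At that point $\mathcal P(B_\epsilon\mp u)\le0$. But $[u]\le[B_\epsilon]$ at that time, so the two inequalities give $\mathcal P(B_\epsilon\mp u)>0$. This is a contradiction. Let $\epsilon\to0$. ∎

Fix $g\in\mathcal B$, $t_0\in(0,T)$, $x_0\in\mathbb R^3$, a unit vector $e$, and $0<\varepsilon<|\gamma|/2$. For large $R$ put
$$L=R^{1+\gamma/2+\varepsilon},\qquad J=R^{\gamma+2}L^3,\qquad d=\frac{e\cdot(x-x_0)-R(t-t_0)}L .$$
Note that $R^{-1/2}\le L=o(R)$. Take $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1=\chi(0)$, and define the freely streaming beam
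$$G=\chi\Big(\frac{x-x_0-(t-t_0)v}L\Big)\chi\Big(\frac{v-Re}L\Big),\qquad g_R=\frac{G|_{t=0}}\mu .$$
Then $YG=0$, and $|d|\le2$ on the support of $G$. Each Schwartz seminorm of $g_R$ is $O(e^{2R^2/3})$, so $e^{-R^2}g_R\to0$ in $\mathcal S$.

For $0<\theta\le e^{-R^2}$, let
$$f=f^g,\qquad\tilde f=f^{g+\theta g_R},\qquad h=(\tilde f-f)/\theta .$$
Then $h=G$ at $t=0$, and
$$Yh=Q(\tilde f,h)+Q(h,f). \tag{5.2}$$

**Proposition 8.** Let $\delta=1/100$. The following hold for large $R$, uniformly in $\theta$.

**(i)** $|h|\le e^{-\delta R^2}\langle v\rangle^{-6}$ wherever $d+(|v|-R)_+/L\ge5$.

**(ii)** At $(t,x)=(t_0,x_0)$, as $R\to\infty$:

- $h(Re)\to1$;
- $L^{-3}\int h\,dv\to\int\chi$, if $\gamma\le-2$;
- $J^{-1}Q(h,f)(v_0)\to(\int\chi)\,(I-e\otimes e):D_v^2f(v_0)$ for each fixed $v_0$.

*Proof.* **Step 1: barriers.** Put
$$P=\Big\langle\frac{v-Re}L\Big\rangle^{-6}+J\langle v\rangle^{-6}.$$
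Then $G\le8P$ and $P\le CR^6\langle v\rangle^{-6}$. Splitting at $|v|=R/2$ and using $J\ge R^{-5/2}$ gives $[P]\le CJ$.

We also have $\langle v\rangle^{\gamma+2}\le C(L^2+|v-Re|^2)$. Indeed, if $|v-Re|\le R/2$ this follows from $R^{\gamma+2}\le L^2$, and otherwise from $\langle v\rangle\le C|v-Re|$. Hence
$$\langle v\rangle^{\gamma+2}\big(|\nabla P|^2/P+|D^2P|\big)\le CP .$$

Let $\omega$ be smooth and convex, with $\omega(r)=0$ for $r\le-1$ and $\omega(r)=r$ for $r\ge1$. Then $r_+\le\omega(r)\le(r+1)_+$. Define
$$\Phi=d+(2-t)\,\omega\Big(\frac{|v|-R}L\Big).$$
We have $\Phi\le4$ on the support of $G$. The gradient $\nabla_v\Phi$ is parallel to $v$ and vanishes for $|v|\le R-L$. Using also $e\cdot v\le|v|$ and the convexity of $\omega$, we get
$$Y\Phi\le-\frac{(R-|v|)_+}L,\qquad D_v^2\Phi\ge0,\qquad|\nabla_v\Phi|_v^2\le\frac{CR^\gamma}{L^2}=CR^{-2-2\varepsilon}.$$
For every $\Lambda\ge0$, it follows that
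$$\mathcal P(e^{-\Lambda\Phi}P)\ge\Big(\Lambda\frac{(R-|v|)_+}L-C-C\Lambda^2R^{-2-2\varepsilon}\Big)e^{-\Lambda\Phi}P. \tag{5.3}$$

**Step 2: a rough bound.** By (5.2), $\mathcal Ph=c_{\tilde f}h+Q(h,f)$. Also $e^{-|v|^2/10}[P]\le Ce^{-|v|^2/20}P$. Lemma 7, with $B=8e^{At}P$ and a fixed large $A$, gives $|h|\le CP$. Therefore
$$|Q(h,f)|\le Ce^{-|v|^2/20}P. \tag{5.4}$$

**Step 3: proof of (i).** Let $\Lambda=R^2/80$. For $|v|>R/2$, (5.4) gives $|Q(h,f)|\le Ce^{-\Lambda}P$. So $h$ satisfies the hypothesis of Lemma 7 with
$$w=C_0e^{-|v|^2/10}\mathbf 1_{|v|\le R/2},\qquad S=Ce^{-\Lambda}P.$$
Take
$$B=8e^{At}\big(e^{-\Lambda(\Phi-4)}+e^{-\Lambda}\big)P,\qquad A=C_1(1+R^{2-2\varepsilon}).$$
Then $B\ge G$ at $t=0$. For $|v|\le R/2$ we have $\Phi=d$, which is the minimum of $\Phi$ over all velocities. Thus $[B]\le CJB/P$ for those $v$, and so $w[B]\le CB$ everywhere.

By (5.3), Lemma 7 applies if $C_1$ is large. Where $\Phi\ge5$ it gives $|h|\le16e^{A-\Lambda}P$. Since $A=o(R^2)$, this proves (i).

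**Step 4: proof of (ii).** The function $u=h-G$ vanishes at $t=0$, and
$$\mathcal Pu=c_{\tilde f}u+Q(u,f)+Q(\tilde f,G)+Q(G,f).$$
By (5.1), the last two terms are bounded by
$$S=C\mathbf 1_{|d|\le2}\big(R^{-2\varepsilon}\mathbf 1_{|v-Re|\le L}+Je^{-|v|^2/10}\big).$$
Since $0\le\Phi-d\le2L^{-1}|v|\mathbf 1_{|v|\ge R/2}\le C|v|^{3/2}$, we have
$$e^{-\Phi}\le e^{-d}\le Ce^{|v|^2/20}e^{-\Phi}. \tag{5.5}$$
Splitting at $|v|=R/2$ also shows that $\langle v\rangle^{-2}\le C\frac LR\big(1+\frac{(R-|v|)_+}L\big)$. Hence
$$S\le\eta\Big(1+\frac{(R-|v|)_+}L\Big)e^{-\Phi}P,\qquad\text{where }\eta=C\Big(R^{-2\varepsilon}+\frac LR\Big)\to0 .$$

Take $B=\eta e^{At}e^{-\Phi}P$. By (5.5), $e^{-|v|^2/10}[B]\le CB$. By (5.3) with $\Lambda=1$, Lemma 7 applies for a fixed large $A$.

At $(t_0,x_0)$ we have $\Phi\ge0$ and $G=\chi((v-Re)/L)$. Thus $|h-G|\le C\eta P$ there. The three limits hold with $G$ in place of $h$. For the third, note that $R^{-\gamma-2}a(v_0-w)\to I-e\otimes e$ uniformly for $|w-Re|\le L$, and that $c_G(v_0)=O(R^\gamma L^3)=o(J)$. The errors are negligible because
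$$P(Re)\le C,\qquad\int P\,dv\le C(L^3+J),\qquad[P]\le CJ,$$
and $J\le L^3$ when $\gamma\le-2$. ∎

## 6. Proof of Theorem 3

### 6.1 Gevrey functions have no sharp fronts

Suppose $N$ nodes in an interval $I$ are at least $|I|/(6N)$ apart. The absolute values of their Lagrange basis polynomials sum to at most $(12N)^{N-1}/(N-1)!\le e^{4N}$ on $I$. Hence
$$\sup_I|u|\le e^{4N}\max_{\rm nodes}|u|+\frac{|I|^N}{N!}\sup_I|u^{(N)}|. \tag{6.1}$$

**Lemma 9.** Fix $n,\varepsilon>0$ and $\sigma\ge1$, and put $l=R^{2-2\sigma-\varepsilon}$. Suppose that $|u|\le ne^{-\delta R^2}$ on $[5,6]$, and that
$$|u^{(N)}|\le e^{R^2}n^{N+1}N!^\sigma l^N\quad\text{on }[0,6]\text{ for all }N.$$
Then $|u(0)|\le(n+1)e^{-\delta R^2/2}$ for $R\ge R_0(n,\varepsilon)$.

*Proof.* Use (6.1) on $[0,6]$ with $N=\lfloor\delta R^2/8\rfloor$ and nodes $5+j/N$, $0\le j<N$. The first term is at most $ne^{-\delta R^2/2}$. The second is at most $ne^{R^2}(6nR^{-\varepsilon})^N$, which is below $e^{-\delta R^2/2}$ for large $R$. ∎

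Two choices of $\varepsilon$ will be used, both in $(0,|\gamma|/2)$:

- If $\varepsilon=s_t-\sigma$, then $l=L/R$.
- If $\gamma<-2$ and $\varepsilon=s-\sigma$, then $l=L$.

In both cases $l\to0$.

### 6.2 The whole space

**Part (a).** Fix a rational $\sigma\in(1,s_t)$, an integer $n$, and a closed ball $U\subset(0,T)\times\mathbb R^6$ with rational center and radius. The set
$$E=\{g\in\mathcal X(\mathbb R^3):\ \sup_U|\partial_t^Nf^g|\le n^{N+1}N!^\sigma\ \text{for all }N\}$$
is closed. There are countably many such sets, so by Baire's theorem it suffices to show that $E$ has empty interior. Suppose that $g$ is an interior point.

We may assume that $H=D_v^2f^g(z_0)\ne0$ at some interior point $z_0=(t_0,x_0,v_0)$ of $U$. Otherwise $D_v^2f^{\theta g}$ would vanish on $U$ for all $\theta$ near $1$. Lemma 6(2), applied to pairings with test functions, would then give $D^2\mu=0$ on $U$, which is false.

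Choose $e$ with $(I-e\otimes e):H\ne0$. This is possible, since otherwise $H=(\operatorname{tr}H)I$, which forces $H=0$.

Apply Section 5 with $\varepsilon=s_t-\sigma$ and $\theta=e^{-R^2}$. For large $R$, both $g$ and $g+\theta g_R$ lie in $E$, so
$$|\partial_t^Nh|\le2e^{R^2}n^{N+1}N!^\sigma\quad\text{on }U.$$
Fix a small closed cube $\mathcal C$ in the interior of $U$, with vertex $z_0$, on which $t\le t_0$ and $e\cdot(x-x_0)\ge0$. For $(t,x,v)\in\mathcal C$, put $u(r)=h(t-rL/R,x,v)$. Along this segment $d\ge r$. Proposition 8(i) and Lemma 9 give
$$\sup_{\mathcal C}|h|\le Ce^{-\delta R^2/2}.$$

By Theorem 1, $\|h\|_{C^m(\mathcal C)}\le C_me^{R^2}$ for each $m$. Interpolating with a fixed large $m$ gives $\|h\|_{C^2(\mathcal C)}\le Ce^{-\delta R^2/4}$. Then (5.2) implies
$$|Q(h,f)(z_0)|=|Yh-Q(\tilde f,h)|(z_0)\le Ce^{-\delta R^2/4}.$$
But Proposition 8(ii) gives $|Q(h,f)(z_0)|\ge cJ\ge cR^{-5/2}$. This contradiction proves (a).

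**Part (b), and part (c) on $\mathbb R^3$.** Take a rational $\sigma\in(1,s)$ and $\varepsilon=s-\sigma$. Define the closed sets $E$ by the relevant $G^\sigma$ bound, and suppose again that one has an interior point.

- For regularity in $x$, repeat the proof of (a) with $u(r)=h(t,x+rLe,v)$.
- For uniform regularity in $v$ at $(t_0,x_0)$, take $u(r)=h(t_0,x_0,(R+rL)e)$.
- For the density at time $t_0$ on a ball centered at $x_0$, take $u(r)=\int h(t_0,x_0+rLe,v)\,dv$.

In the last two cases, Proposition 8(i) and Lemma 9 give $|u(0)|\le Ce^{-\delta R^2/2}$. Proposition 8(ii) gives $u(0)\to1$ and $u(0)\ge cL^3$ respectively, a contradiction.

### 6.3 The torus

Fix rationals $t_0\in(0,T)$ and $\sigma\in(1,s)$. For each ball in a countable basis of $\mathbb T^3$, choose a nonzero cutoff $\zeta\ge0$ of class $G^\sigma$ supported in it. Let $\ell_k(f)$ be the $k$-th Fourier coefficient of $\zeta\int f(t_0,\cdot,v)\,dv$. Then $|\ell_k(f)|\le C\|f\|_W$ uniformly in $k$.

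If $\rho(t_0,\cdot)$ is $G^\sigma$ on that ball, then $g$ belongs, for some $n$, to the closed set
$$E=\{g\in\mathcal X(\mathbb T^3):\ |\ell_k(f^g)|\le ne^{-|k|^{1/\sigma}/n}\ \text{for all }k\in\mathbb Z^3\}.$$
Suppose that $E$ has an interior point $g_0$. We transfer this bound to the linearized equation on $\mathbb T^3$, and then to $\mathbb R^3$.

**Step 1: the linearized density.** For smooth $g$ with finite $C^8$ norm, periodic or not, put $h_\theta=(f^{\theta g}-\mu)/\theta$. By Lemma 6(1), the limit
$$\mathcal Lg=\lim_{\theta\to0}\int h_\theta(t_0,\cdot,v)\,dv$$
exists uniformly in $x$. We have
$$Yh_\theta=Q(\mu,h_\theta)+Q(h_\theta,\mu)+\theta Q(h_\theta,h_\theta),$$
and by (2.5) the last term is a source of size $O(\theta)$. Applying Proposition 5 to linear combinations of such functions shows that $\mathcal L$ is linear and that
$$|\mathcal Lg(y)|\le C\|\psi_yg\|_{H^2L^2}. \tag{6.2}$$
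By uniqueness, $\mathcal L$ commutes with translations in $x$ and with simultaneous rotations of $(x,v)$.

**Step 2: a bound on the torus.** There are a convex neighborhood $\mathcal V\subset\mathcal X(\mathbb T^3)$ of $0$ and $r>0$ such that $g+\theta g_0\in E$ for all $g\in\mathcal V$ and $\theta\in[1-r,1]$. Lemma 6(2) gives
$$|\ell_k(f^g)|\le Ce^{-c|k|^{1/\sigma}}\qquad(g\in\mathcal V).$$
By Lemma 6(1), for $g\in\mathcal V$ and $0<\theta\le1$,
$$|\widehat{\zeta\mathcal Lg}(k)|\le C\theta^{-1}e^{-c|k|^{1/\sigma}}+C\theta .$$
Optimize in $\theta$ and use linearity. With a smaller $c$ and a translation-invariant Schwartz norm $p$, we obtain $|\widehat{\zeta\mathcal Lg}(k)|\le Cp(g)e^{-c|k|^{1/\sigma}}$.

Apply this to $g(\cdot+y,\cdot)$, multiply by $e^{-ik\cdot y}$, and average over $y$. The average of the coefficients is $\hat\zeta(0)\widehat{\mathcal Lg}(k)$. Therefore
$$|\widehat{\mathcal Lg}(k)|\le Cp(g)e^{-c|k|^{1/\sigma}}\qquad\text{for all }g\in\mathcal S(\mathbb T^3\times\mathbb R^3). \tag{6.3}$$

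**Step 3: passage to $\mathbb R^3$.** Let $g_R$ be the compactly supported beam datum of Section 5, with $x_0=0$ and $\varepsilon=s-\sigma$. Let $F$ be the Fourier transform on $\mathbb R^3$ of $e^{-R^2}\mathcal Lg_R$.

The datum is supported in $|x|\le2R$. So for large $R$, (6.2) gives $|\mathcal Lg_R(y)|\le e^{3R^2/4-|y|}$. Hence $F$ is holomorphic and bounded by $1$ on $\{|\operatorname{Im}\xi|\le1/2\}$.

Rotate $g_R$ arbitrarily and then periodize it in $x$. The result has $p$-norm at most $e^{R^2}$ for large $R$. By (6.2), $\mathcal L$ commutes with periodization. The Fourier coefficients of a periodization are, up to a constant, the lattice values of the Fourier transform. Since the rotation is arbitrary, (6.3) gives
$$|F(\xi)|\le Ce^{-c|\xi|^{1/\sigma}}\quad\text{whenever }|\xi|^2\text{ is a sum of three integer squares}. \tag{6.4}$$

By Legendre's theorem, every positive integer congruent to $1$ modulo $4$ is such a sum. So near a large radius $r$, the radii in (6.4) have gaps $O(1/r)$.

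Take $N=\lfloor c_1r^{1/\sigma}\rfloor$ with $c_1$ small. We can choose $N$ of these radii in $I=[r,r+\frac14]$ at least $|I|/(6N)$ apart. Along any ray, Cauchy's estimate bounds the $N$-th derivative of $F$ by $2^NN!$. For $|\xi|=r$, (6.1) now gives
$$|F(\xi)|\le Ce^{4N}e^{-cr^{1/\sigma}}+2^{-N}\le Ce^{-c'r^{1/\sigma}}.$$
For bounded $r$ the same estimate follows from $|F|\le1$. Fourier inversion yields
$$|D_x^N\mathcal Lg_R|\le e^{R^2}C^{N+1}N!^\sigma\quad\text{on }\mathbb R^3\text{ for all }N,$$
with $C$ independent of $R$.

**Step 4: contradiction.** Apply Proposition 8 with $g=0$ and let $\theta\to0$. The function $u(r)=\mathcal Lg_R(rLe)$ satisfies $|u|\le Ce^{-\delta R^2}$ on $[5,6]$ and $u(0)\ge cL^3$. By Step 3, this contradicts Lemma 9.

Thus $E$ has empty interior, and Baire's theorem completes the proof of Theorem 3. ∎
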